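# A Truthful Constant-Factor Mechanism for Combinatorial Auctions with Budget-Additive Bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time, universally truthful mechanism for combinatorial auctions with budget-additive bidders whose expected welfare is a constant fraction of the optimum. All caps and item values are private, and we make no distributional or large-market assumption. The best previous approximation ratio was $O(\log\log m)$ for $m$ items. The mechanism posts item prices. It also works online, either in random order or with a single sample per bidder.

## 1. Introduction

There are $n$ bidders and a set $M$ of $m$ indivisible items. Bidder $i$ has a private *budget-additive* valuation
$$v_i(S)=\min\Big\{B_i,\ \sum_{j\in S}b_{ij}\Big\}$$
and maximizes value minus payment. Let $\mathrm{OPT}$ be the maximum total value of an allocation. A randomized mechanism is *universally truthful* if truthful reporting is a dominant strategy for every outcome of its coins.

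In their study of Fisher markets with these utilities, Bei, Garg, Hoefer and Mehlhorn [4] write that "a truthful mechanism with constant-factor approximation for budget-additive utilities is one of the most interesting open problems in combinatorial auctions." We solve this problem.

### Previous results

Without incentives, a $4/3$-approximation is computable in polynomial time [6]. Polynomial-time deterministic VCG-based mechanisms cannot achieve any constant ratio unless $\mathrm{NP}\subseteq\mathrm{P/poly}$ [5]. Universally truthful mechanisms progressed as follows.

| Ratio | Source |
|---|---|
| $O(\log^2 m)$ | Dobzinski, Nisan and Schapira [9] |
| $O(\log m\log\log m)$ | Dobzinski [7] |
| $O(\log m)$ | Krysta and Vöcking [14] |
| $O(\sqrt{\log m})$ | Dobzinski [8] |
| $O((\log\log m)^3)$ | Assadi and Singla [2] |
| $O((\log\log m)^2)$ | Assadi, Kesselheim and Singla [1] |
| $O(\log\log m)$ | Rubinstein and Singla [15] |

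These results hold for the larger class of XOS valuations, given demand queries. Polynomial-time implementations for explicitly given budget-additive valuations are stated in [8, 2].

To our knowledge, no ratio better than $O(\log\log m)$ was known for budget-additive bidders, even with demand queries and even under truthfulness in expectation. The truthful-in-expectation constant-factor mechanism of [10] applies to matroid rank sums, which do not include all budget-additive valuations.

### New results

**Theorem 1.** There are an absolute constant $c_0>0$ and a universally truthful, individually rational mechanism for budget-additive bidders whose expected welfare is at least $c_0\,\mathrm{OPT}$ on every instance. Its running time is polynomial in the binary encoding length of the rational input $(B_i,b_{ij})$.

**Corollary 2.** The same guarantees hold online in each of the following models.

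1. The valuations are adversarial, $n$ is known, and bidders arrive in uniformly random order.
2. The valuations are drawn independently from unknown distributions, bidders arrive in a fixed known order, and the seller has one sample from each distribution. The benchmark is $\mathbb E[\mathrm{OPT}]$.

The best previous truthful ratio in both online models was also $O(\log\log m)$ [15]. Our constant $c_0$ is extremely small, and we do not optimize it. We make no claim for general submodular valuations.

### The idea

Posted prices fail when an item is sold cheaply before the bidder who needs it arrives. One would like to price each item above what a group of sample bidders would pay for it. But what they would pay depends on the other prices, which are being set from the same sample. The mechanisms of [2, 1, 15] handle this circularity by learning prices over a growing number of rounds.

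We avoid the circularity by setting aside some random items as *stock*. A bidder never pays more for an item than the price of a leftover stock item that she values at least as highly. This gives a *ceiling* on what she would pay for each of the other, *reserved*, items. Her ceilings are valid whatever the reserved items cost. We can therefore price reserved items above the ceilings of sample groups and appeal to symmetry.

The main task is to keep the sum of these prices at $O(\mathrm{OPT})$. Excessive ceilings come only from bidders who have far more attractive items than they need. Such bidders can be satisfied cheaply from a small random part of the market, using the same construction on smaller groups. This leads to a tree of shops. The samples and items used at depth $k$, and the error incurred there, all decrease geometrically in $k$.

Several ingredients are standard. Random sampling and the revenue-plus-utility analysis of posted prices come from [9, 11]. Sample-based thresholds and deferred coin flips appear in [13, 3]. Our multipliers are a one-pass analogue of the inverse bang-per-buck ratios of a Fisher market, as in [4].

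## 2. Preliminaries

For a vector $x$, write $x(S)=\sum_{j\in S}x_j$. Without changing any valuation, assume $B_i>0$ and $0\le b_{ij}\le B_i$. A set $S$ *satiates* $i$ if $b_i(S)\ge B_i$. A *demand set* maximizes value minus price among the items offered.

A number is *dyadic* if it equals $2^z$ for an integer $z$. Let $\mathrm{up}(x)$ be the smallest dyadic number that is at least $x$, with $\mathrm{up}(0)=0$. All constants hidden in $O(\cdot)$ are absolute.

Fix an optimal partition $(O_1,\dots,O_n)$ of $M$, and call $i$ the *owner* of the items in $O_i$. For $j\in O_i$, let $w_j=b_{ij}$ if $b_i(O_i)\le B_i$, and let $w_j=b_{ij}B_i/b_i(O_i)$ otherwise. Then
$$v_i(O_i)=w(O_i),\qquad v_i(S)\ge w(S)\ \text{ for }S\subseteq O_i,\qquad w(M)=\mathrm{OPT}. \tag{1}$$

The first lemma is the known tractability of knapsack with divisible sizes [12].

**Lemma 3.** If all prices are zero or dyadic, a demand set and a cheapest satiating set (if one exists) can be computed in polynomial time.

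*Proof.* Take all free items and scale the other prices to integer powers of two. We first show how to maximize any additive profit subject to total price at most an integer $z$.

Discard items of negative profit. Allow dummy items of price 1 and profit 0, so that the total price may be assumed to equal $z$. Some optimum uses a prefix of the price-1 items in order of decreasing profit, and the length of this prefix has the parity of $z$. Take the first such item if $z$ is odd, and merge the remaining ones in consecutive pairs. Then halve all prices and recurse with $\lfloor z/2\rfloor$. Dummies need not be stored, so this takes polynomial time.

Binary search now finds the least price $z^*$ of a satiating set, with $z^*=\infty$ if there is none. A demand set is either a cheapest satiating set or a set maximizing $b_i(S)$ minus its price among sets of price less than $z^*$. ∎

The next lemma finds one inexpensive set that contains everything a bidder needs from a stock, whatever she buys elsewhere.

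**Lemma 4 (cover).** Let $R$ be a set of items with dyadic prices $\pi_j$ and values $b_j$. Let $R^+=\{j\in R:b_j>\pi_j\}$ and $e>0$. One can compute in polynomial time a set $Q\subseteq R^+$ with $\pi(Q)\le 6e$ such that the following holds. For every $T\subseteq R^+$ with $\pi(T)\le e$, some $T'\subseteq Q$ has $\pi(T')=\pi(T)$ and $b(T')\ge b(T)$.

*Proof.* Let $\theta_0$ be the largest dyadic number that is at most $e$. Start with $Q=\emptyset$. Perform a round for each $\theta=\theta_0,\theta_0/2,\dots$ that is at least the smallest price in $R^+$.

In round $\theta$, list the items of $R^+\setminus Q$ of price at most $\theta$ by decreasing $b_j/\pi_j$. Let $Q_\theta$ be the shortest prefix of total price at least $2\theta$, or the whole list if there is no such prefix. Add $Q_\theta$ to $Q$. Since $\pi(Q_\theta)\le3\theta$, the final set has $\pi(Q)\le6e$.

We modify $T$ so that, after round $\theta$, its part outside the current $Q$ costs less than $\theta$. Before the round this part, $T_0$, costs less than $2\theta$. So all its items have price at most $\theta$ and appear in the list.

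Suppose $\pi(T_0\setminus Q_\theta)\ge\theta$. Then $Q_\theta$ is not the whole list, so $\pi(Q_\theta)\ge2\theta$. Also $\pi(T_0\cap Q_\theta)<\theta$, so $\pi(Q_\theta\setminus T)>\theta$.

Any collection of dyadic numbers, each at most $\theta$ and with sum at least $\theta$, has a subcollection with sum exactly $\theta$: add them in decreasing order. We may thus exchange a subset of $T_0\setminus Q_\theta$ of price $\theta$ for a subset of $Q_\theta\setminus T$ of price $\theta$. By the order of the list, $b(T)$ does not decrease. The part outside $Q$ now costs less than $\theta$.

At the end, the part outside $Q$ costs less than any item of $R^+$, so it is empty. ∎

**Lemma 5 (unions of prefixes).** Fix $\nu$ linear orders of a finite set $U$. Let $R$ contain each element independently with probability at least $\mu\in(0,1]$. Let $Z$ be a union of one prefix from each order, where the prefixes may be empty and may depend arbitrarily on $R$ and on other randomness. Then
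$$\mathbb E|Z|\le\frac4\mu\,\mathbb E|Z\cap R|+\frac{16\nu}{\mu^2}.$$

*Proof.* For a fixed set $X$,
$$\mathbb E\exp\big(\mu|X|/4-|X\cap R|\big)\le\exp\big(\mu|X|/4-\mu|X|/2\big)=\exp(-\mu|X|/4).$$
A union of prefixes is determined by the numbers $z_1,\dots,z_\nu\ge0$ of new elements contributed by the successive prefixes. Its size is $z_1+\dots+z_\nu$. Summing over all such unions $X$ gives
$$\sum_X \exp(-\mu|X|/4)\le\big(1-\exp(-\mu/4)\big)^{-\nu}\le(1+4/\mu)^\nu .$$
By Jensen's inequality,
$$\mathbb E\max_X\big(\mu|X|/4-|X\cap R|\big)\le\nu\ln(1+4/\mu)\le4\nu/\mu .$$
Take $X=Z$ and rearrange. ∎

## 3. The mechanism

Let $K=\lceil(\log_2m)/15\rceil$. For $0\le k\le K$, set
$$\tau=2^{-10},\qquad \rho_k=\tau\,8^{-k},\qquad H_k=2^{k+3},\qquad \mu_k=2^{-4k-6}.$$
For integers $0\le s<15K$, let $\gamma_s$ be the largest dyadic number that is at most $(s+1)^{-2}$.

We use the complete 8-ary tree of depth $K$. Its nodes at depth $k$ are the strings in $\{1,\dots,8\}^k$, and its root is denoted $o$.

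### 3.1 Random choices

All the following choices are mutually independent and do not depend on the reports.

Each bidder receives a uniformly random *address* in $\{1,\dots,8\}^K$. She also receives exactly one *role*.

| Role | Probability |
|---|---|
| pilot | $1/2$ |
| buyer | $\tau$ |
| member of the base group $D_k$, for each $0\le k\le K$ | $H_k^2\rho_k$ |
| member of the sample group $G_{k,\ell}$, for each $0\le k\le K$ and $1\le\ell\le H_k$ | $\rho_k$ |
| idle | the remainder |

The non-idle probabilities sum to at most $1/2+140\tau<1$. Only buyers receive items or pay.

Each item receives at most one *slot*. For each node $u$ of depth $k$, it is *reserved at $u$* with probability $\mu_k$. For each $0\le s<15K$, it is *stocked at $u$ with height $s$* with probability $\mu_k\gamma_s$. The total probability of receiving a slot is at most $3\sum_k8^k\mu_k<1/8$.

### 3.2 Multipliers and base prices

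Start with $r^1=0\in\mathbb R^M$. For $i=1,\dots,n$, define
$$\alpha_i=\max\Big\{\alpha\in[0,1]:\sum_j(\alpha b_{ij}-r^i_j)^+\le B_i\Big\},\qquad d_{ij}=(\alpha_ib_{ij}-r^i_j)^+ .$$
Put $r^{i+1}=r^i+d_i$ if $i$ is a pilot, and $r^{i+1}=r^i$ otherwise. The *base prices* at depth $k$ are
$$a^k_j=\mathrm{up}\Big(\max_{i\in D_k}\alpha_ib_{ij}\Big).$$
Empty maxima are $0$ and empty minima are $\infty$. The mechanism computes $\alpha_i$ only for pilots and members of base groups. The other multipliers are used only in the analysis.

### 3.3 Shops and visits

Each node $u$, say of depth $k$, has a *shop* with two kinds of items.

- An item $j$ stocked at $u$ with height $s$ has price $\pi_j=2^sa^k_j$. It is left out of the shop if $a_j^k=0$.
- An item $j$ reserved at $u$ has price $q^u_j$, defined in Section 3.4.

A bidder $i$ *visits* the shop with an incoming *limit* $e>0$. Let $R$ be the remaining stock and $P$ the remaining reserved items. The visit is the following computation.

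1. Compute the cover $Q$ of Lemma 4 for $(R,b_i,e)$, and remove $Q$ from $R$.
2. With the updated $R$, define for every $j\in M$ the *ceiling*
$$t_{ij}=\min\Big\{b_{ij},\ e,\ \min\{\pi_{j'}:j'\in R,\ b_{ij'}\ge b_{ij}\}\Big\}.$$
3. Let $z$ be the least price of a subset of $P$ that satiates $i$. The outgoing limit is $\min\{e,\ z+B_i/m\}$.
4. Remove from $P$ every item $j$ with $t_{ij}>q^u_j/2$.

To *run a group $G$ at $u$*, start with full copies of all shops in the subtree of $u$. Process the members of $G$ in index order. Member $i$ starts with limit $B_i$ at the leaf obtained by replacing the first $k$ digits of her address by $u$. She visits the shops from that leaf up to and including $u$, and each outgoing limit becomes her next incoming limit. Let
$$T^u_j(G)=\max_{i\in G}t_{ij},$$
where the ceilings are those computed at $u$.

Steps 3 and 4 at $u$ do not affect any ceiling at $u$. Hence **$T^u(G)$ does not depend on the reserved items of $u$ or on their prices.** It can be computed before those prices are set.

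### 3.4 Prices of reserved items

Process the nodes from the leaves to the root. For a node $u$ of depth $k$ and every $j\in M$, set
$$q^u_j=\mathrm{up}\Big(2\max_{1\le\ell\le H_k}T^u_j(G_{k,\ell})\Big).$$
These runs are simulations and allocate nothing.

### 3.5 The sale

The *real run* is the run of all buyers at the root. Let $\Gamma\ge32$ be a dyadic absolute constant, fixed in Section 6. A fair coin selects one of two sales.

- **Sale A.** Perform the real run. Buyer $i$ is offered, at the shop prices, all items that remain in the shops on her path just before her turn. She receives a demand set contained in the items removed during her visits, and pays its price. Lemma 6 shows that such a set exists.
- **Sale B.** Ignore the slots. Offer all of $M$ at prices $q^o_j/(2\Gamma)$ to the buyers in index order. Each buys a demand set among the unsold items.

## 4. Truthfulness and running time

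**Lemma 6.** In Sale A, some demand set for buyer $i$'s entire offer consists only of items removed during her visits.

*Proof.* For each limit $e$ that she holds, her maximum utility is at least $B_i-e$. This is clear for $e=B_i$, and Step 3 preserves it because the set found there is on offer. Her value is at most $B_i$, so every demand set costs at most each of her limits.

Take a demand set $S$ and drop every item whose price is at least $b_{ij}$. This does not reduce her utility. In each shop, use Lemma 4 to replace the stock part of $S$ by a subset of the cover $Q$. The result, still called $S$, is a demand set whose stock items are all removed in Step 1.

Let $j\in S$ be reserved at $u$, and let $e$ be her incoming limit there. Then $q^u_j<b_{ij}$ and $q_j^u\le e$. A stock item $j'$ that remains at $u$ after Step 1 is on offer and is not in $S$. If $b_{ij'}\ge b_{ij}$, optimality of $S$ forces $q^u_j\le\pi_{j'}$. Thus $q^u_j\le t_{ij}$.

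All three terms defining $t_{ij}$ are positive, so $t_{ij}>q^u_j/2$. Hence $j$ is removed in Step 4. ∎

Both sales therefore produce feasible allocations.

Fix all the coins. A non-buyer receives nothing and pays nothing. A buyer's offer depends only on the reports of non-buyers and of earlier buyers, and she receives an optimal bundle from that offer for her reported valuation. The mechanism is thus universally truthful and individually rational.

The tree has $O(m^{1/5})$ nodes, so there are polynomially many visits. By Lemmas 3 and 4, each takes polynomial time. In Sale A it suffices, by Lemma 6, to apply Lemma 3 to the removed items. Lemma 3 also applies in Sale B.

Each multiplier is found by solving a one-variable piecewise linear equation. Scale the input to integers. If $\alpha_i<1$, then $\alpha_i=(B_i+r^i(X))/b_i(X)$ for $X=\{j:d_{ij}>0\}$. A common denominator therefore grows by a factor of at most $b_i(M)$ in that step. All numbers have polynomial length.

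## 5. The total price is bounded

From now on the reports are truthful. We show that, outside an exceptional set of items, the prices $q^o$ sum to $O(\mathrm{OPT})$ in expectation.

### 5.1 The multipliers

For the fixed instance, all $\alpha_i$ and $d_{ij}$ are determined by the set of pilots. From $b_{ij}\le B_i$ and the definitions,
$$\alpha_i\ge1/m,\qquad d_{ij}\le\alpha_ib_{ij}\le\alpha_iB_i,\qquad d_i(M)\le B_i,\qquad \alpha_i<1\Rightarrow d_i(M)=B_i. \tag{2}$$
Put $W=\mathbb E\sum_{i=1}^n d_i(M)$.

**Lemma 7.**

(a) $W\le8\,\mathrm{OPT}$.

(b) $\mathbb E\,a^k(M)\le2W$ for every $k$.

(c) Let $y\ge0$ be any random vector, possibly dependent on all the coins. For every integer $k\ge0$,
$$\mathbb E\sum_{i,j}d_{ij}\,\mathbf 1[\alpha_ib_{ij}\le y_j]\le k\,\mathbb E\,y(M)+2^{-k}W.$$

*Proof.* Associate with $(i,j)$ the possibly empty interval $(r^i_j,\alpha_ib_{ij}]$, of length $d_{ij}$. It is determined before we reveal whether $i$ is a pilot. If she is, all later intervals for $j$ are disjoint from it.

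(a) Call $i$ *full* if $b_i(O_i)\ge B_i/2$. The caps of the full bidders sum to at most $2\,\mathrm{OPT}$.

If $i$ is not full, then $b_{ij}\le2w_j$ for every $j$. For $j\in O_i$ this holds because $w_j=b_{ij}$. Otherwise, moving $j$ to $i$ gains at least $\min\{b_{ij},B_i/2\}\ge b_{ij}/2$ and, by (1), loses at most $w_j$. Optimality gives the claim.

The intervals for $j$ of the non-full pilots are thus disjoint subsets of $[0,2w_j]$. Hence $\sum_{i\text{ pilot}}d_i(M)\le4\,\mathrm{OPT}$ always. The expectation of this sum is $W/2$.

(b) For every $i$ we have $\alpha_ib_{ij}\le r_j^i+d_{ij}\le\sum_{i'}d_{i'j}$. Rounding up loses a factor of at most 2.

(c) Let $L_j(x)$ be the number of intervals for $j$ that contain $x$. Each time such an interval appears, its bidder is a pilot with probability $1/2$, and in that case it is the last one. So
$$\Pr[L_j(x)\ge t+k]\le2^{-k}\Pr[L_j(x)\ge t]\qquad(t\ge1).$$
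Summing over $t$ gives $\mathbb E(L_j(x)-k)^+\le2^{-k}\mathbb EL_j(x)$. For every outcome,
$$\sum_id_{ij}\mathbf 1[\alpha_ib_{ij}\le y_j]\le\int_0^{y_j}L_j(x)\,dx\le ky_j+\int_0^\infty(L_j(x)-k)^+dx .$$
Sum over $j$ and take expectations, using $\int_0^\infty L_j(x)\,dx=\sum_i d_{ij}$. ∎

Let $h_i=\lceil\log_2(1/\alpha_i)\rceil$, so that $0\le h_i\le15K$. For an integer $s$, we have $h_i>s$ if and only if $\alpha_i<2^{-s}$.

### 5.2 Symmetry

Fix a node $u$ of depth $k$. We use the following notation.

- $N_u$ is the set of buyers whose address begins with $u$. Inside the subtree of $u$, the real run is exactly the run of $N_u$ at $u$.
- $F_u$ is the set of items that have no slot at a proper descendant of $u$ and are not stocked at $u$. Items belong to $F_u$ independently, each with probability at least $7/8$.
- For a group $G$, let $Y_k(G)=\{j:\alpha_ib_{ij}\le a^k_j\text{ for all }i\in G\}$. Let $Y_k=\bigcap_\ell Y_k(G_{k,\ell})$.

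Two facts follow from the construction.

**(S) Symmetry.** Condition on the slots, the pilots, the base groups, and the sample groups of depth greater than $k$ with their addresses. This fixes the shops below $u$ and the priced stock of $u$. The incoming limits and ceilings at $u$ are then a fixed function of the group being run, where a group includes its members' last $K-k$ address digits. The groups $N_u,G_{k,1},\dots,G_{k,H_k}$ are exchangeable, because every remaining bidder independently joins each of them with the same probability. If we also condition on $i\in N_u$, the same holds with $N_u\setminus\{i\}$ in place of $N_u$.

**(I) Independence.** Condition on all roles and addresses, on $F_u$, and on the slots of the items outside $F_u$. This fixes $Y_k$, $q^u$, and all ceilings at $u$. The items of $F_u$ are then reserved at $u$ independently, each with probability at least $\mu_k$.

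Call an item $j\in M$ *safe for $i\in N_u$ at $u$* if $j\in Y_k$ and no earlier member of $N_u$ has a ceiling for $j$ at $u$ exceeding $q^u_j/2$. A safe item that is reserved at $u$ is still in the shop when $i$ arrives.

**Lemma 8.** Conditional on the set of pilots and on $i\in N_u$, each item is unsafe for $i$ at $u$ with probability at most $2/(H_k+1)$.

*Proof.* Condition further on the union $D_k\cup\bigcup_\ell G_{k,\ell}$. If it is empty, then $j\in Y_k$. Otherwise fix a member $i'$ of it that maximizes $\alpha_{i'}b_{i'j}$. She belongs to $D_k$ with probability $H_k^2/(H_k^2+H_k)$, and in that case $j\in Y_k$. So $j\notin Y_k$ has probability at most $1/(H_k+1)$.

Deleting $i$ from $N_u$ does not change the ceilings of earlier members. If one of those ceilings exceeds $q^u_j/2$, then
$$T^u_j(N_u\setminus\{i\})>\max_\ell T^u_j(G_{k,\ell}).$$
By (S), this has probability at most $1/(H_k+1)$. ∎

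### 5.3 Small limits give small prices

**Lemma 9.** Let $u$ have depth $k$. Condition on all roles and addresses, and on which items occupy each slot at the proper descendants of $u$. Run a group $G$ at $u$, and let $e_i$ be the incoming limit of $i$ at $u$, which is now fixed. Then
$$\mathbb E\sum_{j\in F_u\cap Y_k(G)}T^u_j(G)\le a^k(M)+\frac{224}{\mu_k^2}\sum_{i\in G}h_i^5e_i .$$

*Proof.* Write $T_j=T^u_j(G)$ and $a_j=a_j^k$. Let $U$ be the set of items of $Y_k(G)$ with no slot at a proper descendant of $u$. It is fixed and contains $F_u\cap Y_k(G)$.

For $j\in U$, (2) gives $T_j\le\max_{i\in G}b_{ij}\le2^{15K}a_j$. Therefore
$$T_j\le a_j+\sum_{s=0}^{15K-1}2^sa_j\,\mathbf 1[T_j>2^sa_j]. \tag{3}$$

Fix $s$, and put $\mu=\mu_k\gamma_s$ and $E_s=\sum_{i\in G:\,h_i>s}e_i$. Let $R_s$ be the set of items stocked at $u$ with height $s$. It contains the items of $U$ independently, each with probability at least $\mu$. For dyadic $p$, define
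$$U_p=\{j\in U:2^sa_j=p\},\qquad Z_p=\{j\in U_p:T_j>p\},\qquad I_p=\{i\in G:h_i>s,\ e_i>p\}.$$
The sets $U_p$ and $I_p$ are fixed by the conditioning. Since $\alpha_ib_{ij}\le a_j$ for $i\in G$ and $j\in U$,
$$i\in G,\ \ j\in U_p,\ \ b_{ij}>p\quad\Longrightarrow\quad h_i>s. \tag{4}$$

*The set $Z_p$ is a union of prefixes.* If $j\in U_p$ and $t_{ij}>p$, then $b_{ij}>p$ and $e_i>p$, so $i\in I_p$ by (4). For each $i$, the ceiling $t_{ij}$ is a nondecreasing function of $b_{ij}$. So $\{j\in U_p:t_{ij}>p\}$ is a prefix of $U_p$ ordered by decreasing $b_{ij}$, with ties broken by index. Thus $Z_p$ is a union of prefixes of $|I_p|$ fixed orders. Summing a geometric series for each bidder gives
$$\sum_pp\,|I_p|\le2E_s .$$

*Stocked items of $Z_p$ lie in covers.* Let $j\in Z_p\cap R_s$. Its price is $p$. If it were never removed, Step 2 with $j'=j$ would give $t_{ij}\le p$ for every $i$. So $j$ belongs to the cover of some $i\in G$. Covers contain only items whose value exceeds their price, so $h_i>s$ by (4). Her cover costs at most $6e_i$. Hence
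$$\sum_pp\,|Z_p\cap R_s|\le6E_s .$$

Apply Lemma 5 to each $U_p$, multiply by $p$, and sum:
$$\mathbb E\sum_pp\,|Z_p|\le\Big(\frac{24}\mu+\frac{32}{\mu^2}\Big)E_s\le\frac{224(s+1)^4}{\mu_k^2}E_s .$$
Insert this into (3) and use $\sum_{s<h}(s+1)^4\le h^5$. ∎

For a buyer $i$, let $e_i^k$ be her outgoing limit at depth $k$ in the real run, and put $e_i^{K+1}=B_i$. Then $e_i^0\le e_i^1\le\dots\le e_i^{K+1}$. Define
$$\Phi_k=\mathbb E\sum_{i\text{ buyer}}h_i^5\,e_i^k .$$

**Lemma 10.** For every node $u$ of depth $k$,
$$\mathbb E\,q^u(F_u\cap Y_k)=O(2^{9k})\,(W+\Phi_{k+1}).$$

*Proof.* We have $q^u_j\le4\sum_\ell T^u_j(G_{k,\ell})$ and $Y_k\subseteq Y_k(G_{k,\ell})$. Apply Lemma 9 to each sample group.

By (S), the sum $\sum_{i\in G}h_i^5e_i$ has the same expectation for $G=G_{k,\ell}$ as for $G=N_u$. The latter expectation is at most $\Phi_{k+1}$. With Lemma 7(b), we obtain the bound $4H_k(2W+224\mu_k^{-2}\Phi_{k+1})$. ∎

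### 5.4 Small prices give small limits

For $0\le k\le K$, let $\mathcal C_k$ be the set of buyers with $15k<h_i\le15(k+1)$. Each $i\in\mathcal C_k$ has $\alpha_i<2^{-15k}$ and $d_i(M)=B_i$. Define
$$\Delta_k=\mathbb E\sum_{i\in\mathcal C_k}e_i^k .$$

**Lemma 11.** $\Delta_k=O(2^{-k})\,(W+\Phi_{k+1})$.

*Proof.* For a buyer $i$, let $u$ denote the depth-$k$ node on her path. Call $j$ *expensive for $i$* if $j\in F_u\cap Y_k$ and $q^u_j>2^{14k}\alpha_ib_{ij}$. Let $J_i$ be the set of items that are expensive for $i$ or unsafe for $i$ at $u$.

We first bound $\mathbb E\sum_{i\in\mathcal C_k}d_i(J_i)$. By Lemma 8, unsafe items contribute at most $2W/(H_k+1)$. For expensive items, set
$$y_j=2^{-14k}\sum_{u'\text{ of depth }k}q^{u'}_j\,\mathbf 1[j\in F_{u'}\cap Y_k].$$
There are $2^{3k}$ such nodes, so Lemma 10 gives $\mathbb E\,y(M)=O(2^{-2k})(W+\Phi_{k+1})$. If $j$ is expensive for $i$, then $\alpha_ib_{ij}\le y_j$. Lemma 7(c) and $k\le2^k$ now give
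$$\mathbb E\sum_{i\in\mathcal C_k}d_i(J_i)=O(2^{-k})(W+\Phi_{k+1}). \tag{5}$$

For $i\in\mathcal C_k$, let $X_i$ be the set of items of $F_u\setminus J_i$ that are reserved at $u$. Say that $i$ *fails* if $d_i(X_i)<\alpha_iB_i$.

Suppose $i$ does not fail. By (2), $b_i(X_i)\ge B_i$. A minimal satiating subset $S\subseteq X_i$ has $b_i(S)\le2B_i$. Its items are safe, so they are present when $i$ visits $u$. They are not expensive, so
$$q^u(S)\le2^{14k}\alpha_i\cdot2B_i\le2\cdot2^{-k}B_i .$$
Also $B_i/m\le\alpha_iB_i\le2^{-k}B_i$. Step 3 therefore gives $e_i^k\le3\cdot2^{-k}B_i$. Buyers who do not fail contribute at most $3\cdot2^{-k}W$ to $\Delta_k$.

A buyer who fails contributes at most $B_i$, and falls under one of three cases.

*Case 1: $d_i(J_i)>B_i/4$.* The expected sum of the caps of these buyers is at most four times (5).

*Case 2: $d_i(F_u)<B_i/2$.* Given the roles and addresses, $d_i(F_u)$ has mean at least $7B_i/8$ and variance at most $\sum_jd_{ij}^2\le\alpha_iB_i^2$. By Chebyshev's inequality, this case has probability at most $8\alpha_i$.

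*Case 3: $d_i(F_u\setminus J_i)\ge B_i/4$, but $i$ fails.* Condition as in (I), which fixes $F_u\setminus J_i$. Then $d_i(X_i)$ has some mean $\lambda\ge\mu_kB_i/4$ and variance at most $\alpha_iB_i\lambda$.

If $\alpha_i\le\mu_k/8$, failure implies $d_i(X_i)<\lambda/2$. By Chebyshev's inequality, this has probability at most $4\alpha_iB_i/\lambda\le16\alpha_i/\mu_k$. If $\alpha_i>\mu_k/8$, the bound $16\alpha_i/\mu_k$ is trivial.

The probabilities in Cases 2 and 3 are $O(2^{-11k})$, and $\mathbb E\sum_{i\in\mathcal C_k}B_i\le W$. Adding the contributions proves the lemma. ∎

### 5.5 Solving the recursion

**Proposition 12.** $\mathbb E\,q^o(F_o\cap Y_0)=O(\mathrm{OPT})$.

*Proof.* For $0\le k\le K+1$, put
$$\Psi_k=W+\sum_{l=k}^K(15(l+1))^5\Delta_l ,$$
so that $\Psi_{K+1}=W$.

Let $k\le K$ and consider the terms of $\Phi_{k+1}$. Buyers with $h_i=0$ contribute nothing. A buyer in $\mathcal C_l$ with $l\le k$ has $h_i\le15(k+1)$ and $e_i^{k+1}\le B_i=d_i(M)$. A buyer in $\mathcal C_l$ with $l>k$ has $h_i\le15(l+1)$ and $e_i^{k+1}\le e_i^l$. Hence
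$$W+\Phi_{k+1}\le(15(k+1))^5W+\Psi_{k+1}\le2(15(k+1))^5\Psi_{k+1}. \tag{6}$$
By Lemma 11 and (6), there is an absolute constant $c$ with
$$\Psi_k=\Psi_{k+1}+(15(k+1))^5\Delta_k\le\big(1+c\,(k+1)^{10}2^{-k}\big)\Psi_{k+1}.$$
The series $\sum_{k\ge0}(k+1)^{10}2^{-k}$ converges, so the product of these factors is bounded independently of $K$. Thus $\Psi_1=O(W)$, and (6) gives $W+\Phi_1=O(W)$. Lemma 10 at the root and Lemma 7(a) finish the proof. ∎

## 6. Welfare

Nothing in Section 5 depends on $\Gamma$. Write $q=q^o$. By Proposition 12, we can fix a dyadic absolute constant $\Gamma\ge32$ such that, on every instance,
$$\mathbb E\,q(F_o\cap Y_0)\le\frac{\tau\Gamma}4\,\mathrm{OPT}. \tag{7}$$

Call $j$ *good* if its owner is a buyer, $j$ is safe for its owner at the root, and $j\in F_o$. This definition refers to the real run, whichever sale is selected. By Lemma 8, with $H_0=8$, each item is good with probability at least
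$$\tau\,(1-2/9-1/8)\ge\tau/2 .$$

Good items lie in $F_o\cap Y_0$. By (7), the good items with $q_j>\Gamma w_j$ have expected $w$-weight at most $\tau\,\mathrm{OPT}/4$. Split the other good items into
$$A=\{j\text{ good}:q_j\le w_j/2\},\qquad A'=\{j\text{ good}:w_j/2<q_j\le\Gamma w_j\}.$$
Then
$$\mathbb E\,w(A)+\mathbb E\,w(A')\ge\tau\,\mathrm{OPT}/4. \tag{8}$$

**Sale A.** The items of $A\cap O_i$ that are reserved at the root are all offered to buyer $i$. By (1), her utility is at least half their $w$-weight. The conditioning in (I) fixes $A$, and each of its items is then reserved at the root with probability at least $\mu_0=1/64$. The expected welfare is therefore at least
$$\mathbb E\,w(A)/128\ge\mathbb E\,w(A)/(4\Gamma).$$

**Sale B.** Each $j\in A'$ has a price between $w_j/(4\Gamma)$ and $w_j/2$. If it is sold, it yields revenue at least $w_j/(4\Gamma)$. The items of $A'\cap O_i$ that are never sold were available to buyer $i$. By (1), her utility is at least half their $w$-weight. Welfare is revenue plus total utility, so it is at least $w(A')/(4\Gamma)$.

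Averaging the two sales and using (8),
$$\mathbb E[\text{welfare}]\ge\frac{\tau}{32\Gamma}\,\mathrm{OPT}.$$
Together with Section 4, this proves Theorem 1. ∎

## 7. Proof of Corollary 2

The mechanism computes all prices from the reports of non-buyers. It then serves the buyers in index order, without using the reports of later buyers.

**Random order.** Draw the roles of the indices $1,\dots,n$ in advance. Give the non-buyer indices to the first arrivals. Give the buyer indices, in increasing order, to the remaining arrivals. Conditional on the mechanism's coins, the assignment of bidders to indices is a uniformly random bijection, so it is independent of those coins. Theorem 1 applies to each fixed bijection.

**One sample.** Index the bidders by arrival order and draw their roles. Use the sample in place of the report of each non-buyer, and give that bidder nothing. Consider the profile formed by the non-buyers' samples and the buyers' true valuations. It has the original product distribution and is independent of the mechanism's coins. Apply Theorem 1 to this profile and take expectations.

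In both models, each buyer receives a demand set from an offer that does not depend on her report. Universal truthfulness and individual rationality are therefore preserved. ∎
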